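\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts,times}
\usepackage{hyperref}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\sD}{{\mathsf D}}
\newcommand{\sN}{{\mathsf N}}
\newcommand{\sM}{{\mathsf M}}
\newcommand{\ii}{{\mathrm i}}
\newcommand{\QI}{Q_{\mathrm I}}
\newcommand{\QII}{Q_{\mathrm{II}}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}

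\title{Dirac eigenvalues determine generic metrics and spin structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a generic smooth metric on a closed spin manifold of dimension at least two, the Dirac spectrum determines the manifold, the metric and the spin structure. The manifold and the metric are already determined by the heat coefficients.
\end{abstract}

\maketitle

\section{Introduction}

Non-isometric closed spin manifolds can have the same Dirac spectrum. There are examples among flat manifolds and spherical space forms, and there are continuous families of nilmanifolds, see \cite{MP, Baer, AB}. These examples come from Lie groups, and a metric without local symmetry should behave differently. For the multiplicities of the eigenvalues this expectation was confirmed in dimension three by Dahl \cite{Dahl}. Whether the Dirac spectrum characterizes a generic metric is stated as an open question by Landi \cite[Section~3]{Landi}, in connection with the proposal to use Dirac eigenvalues as the observables of gravity \cite{LR}. We answer this question.

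\begin{thm}
A generic closed Riemannian spin manifold of dimension at least two is determined, together with its spin structure, by its Dirac eigenvalues.
\end{thm}

Let $D$ be the Dirac operator of a closed Riemannian spin manifold $(M,g)$ of dimension $n$. Its eigenvalues are always counted with multiplicity. They determine the expansion
$$
\Tr e^{-tD^2} \sim \sum_{k\geq 0} a_k(g)\, t^{k-n/2}, \qquad t\to 0 .
$$
The heat coefficients $a_k(g)$ are integrals of local curvature invariants and do not depend on the spin structure. They also give the asymptotic expansion of the spectral action of \cite{CC}. We equip the space $\mathcal R(M)$ of smooth metrics with the $C^\infty$-topology. It is a Baire space, so residual subsets are dense. The precise result is the following.

\begin{thm}\label{main}
Let $M$ be a closed connected spin manifold of dimension $n\geq 2$. There is a residual set $\mathcal G\subset\mathcal R(M)$ such that the following holds for every $g\in\mathcal G$, every spin structure on $M$, and every closed connected Riemannian spin manifold $(M',g')$.
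\begin{enumerate}
\item If $\dim M'=n$ and $a_k(g')=a_k(g)$ for all $k$, then $(M',g')$ is isometric to $(M,g)$.
\item If the two Dirac operators have the same spectrum, then there is an isometry which identifies the spin structures. For $n\equiv 3 \mod 4$ it preserves the orientation.
\end{enumerate}
\end{thm}

The metric $g'$ is not assumed to be generic or close to $g$. For $n\not\equiv 3\mod 4$ the spectrum does not change when the orientation is reversed, so the last restriction is necessary.

For the Laplace operator, generic determination within the finite-dimensional families of flat tori and of hyperbolic surfaces is due to Wolpert \cite{W1,W2}; see \cite{Zel} for a survey of the inverse problem. The generic properties of spectra in \cite{Uhl, Dahl, FHL} are obtained by perturbing finitely many eigenvalues at a time. As in \cite{Dahl} we rely on the conformal covariance of $D$, but we apply it to the heat coefficients. We use two known ideas about these coefficients. Their leading terms, computed in \cite{BGO1, BGO2}, bound the Sobolev norms of an isospectral metric, as in \cite{OPS}. They can also be made very large by small perturbations of the metric, as in \cite{BGK}.

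The proof goes as follows. At high frequency the second variation of the heat coefficients is governed by ordinary differential operators along geodesics (Section~\ref{sec-conf}). If $g$ is generic and $g'$ has the same heat coefficients, then positivity of such an operator passes from $g'$ to $g$ (Section~\ref{sec-pos}). A small concentrated bump in the metric acts on these operators like a delta potential of either sign (Section~\ref{sec-bump}). The interaction of two delta potentials measures the distance between them, and this produces the isometry (Section~\ref{sec-proof}).

\begin{remark}\label{remark}
\begin{enumerate}
\item Given any positive sequence $\delta_k$, the set $\mathcal G$ can be chosen so that the first statement only requires $a_0(g')=a_0(g)$ and $a_k(g')-a_k(g)=O(\delta_k)$.
\item It can also be chosen so that finitely many eigenvalues may be ignored in the second statement.
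\end{enumerate}
\end{remark}

\section{Conformal deformations and heat coefficients}\label{sec-conf}

We write $\Delta=\nabla^*\nabla$ on all tensors, and $\sD=-\ii\,d/ds$ on the line. Geodesics have unit speed. A natural operator is a differential operator built from $\nabla$, the curvature and contractions. Its weight counts derivatives, with the curvature counting as two.

Let $N=2^{[n/2]}$ and $b_k=k!^2/(2k+1)!=\int_0^1(\alpha(1-\alpha))^k d\alpha$. For $k>n$ we normalize the heat coefficients by
$$
a_k=\tfrac12(n-2k)(n-1)N(4\pi)^{-n/2}\frac{(-1)^kb_k}{k!}\,A_k .
$$
The formula of Branson, Gilkey and \O rsted \cite{BGO1,BGO2}, applied to $D^2$, says that
$$
A_k(g)=\frac{1}{(n-1)(2k-n)}\int_M \Big((2k-1)|\nabla^{k-2}\Ric|^2-\frac k2|\nabla^{k-2}\scal|^2\Big)
$$
modulo terms which are at least cubic in the curvature. Let $H$ be a symmetric $2$-tensor on $\RR^n$, and decompose its Fourier transform as
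$\hat H(\xi)=2f\,\mathrm{Id}+\xi\otimes\zeta+\zeta\otimes\xi+\theta$ with $\tr\theta=0$ and $\theta\xi=0$. The quadratic part of $A_k$ at the Euclidean metric is then
\begin{equation}\label{qk}
q_k(H)=(2\pi)^{-n}\!\int|\xi|^{2k}\big(|f|^2+\kappa_k|\theta|^2\big)d\xi,\qquad
\kappa_k=\frac1{4(n-1)}+\frac1{4(2k-n)} .
\end{equation}

Let $\delta_h$ denote the variation of the metric in the direction $h$. Define natural operators $\cH_k$ of weight $2k$, from symmetric $2$-tensors to functions, by
\begin{equation}\label{defH}
\delta_h\Tr(fe^{-tD^2})\sim(n-1)N(4\pi t)^{-n/2}\sum_k\frac{(-t)^kb_k}{k!}\,(\cH_kh,f).
\end{equation}
The Dirac operator of $e^{2f}g$ is unitarily equivalent to $e^{-f/2}De^{-f/2}$. Hence
$\delta_{2fg}\Tr e^{-tD^2}=-2t\partial_t\Tr(fe^{-tD^2})$, compare \cite{BO}. Differentiating once more gives
\begin{equation}\label{hess}
A_k''(g)(2fg,h)=2(\cH_kh,f)-A_k'(g)(2fh).
\end{equation}

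Along a geodesic $\gamma$ let $R(s)$ be the Jacobi operator on $\dot\gamma^\perp$, written in a parallel frame. Let $J(s,t)$ solve $\partial_t^2J+R(t)J=0$ with $J=0$ and $\partial_tJ=\mathrm{Id}$ at $t=s$. For $t$ near $s$ set
$$
\mathbf J=\frac{J(s,t)}{t-s},\qquad \Theta=\det\mathbf J,\qquad
W(s,t)=\Theta^{-1/2}\,\frac{\tr\mathbf J^{-1}}{n-1}.
$$
The function $W$ is smooth and symmetric, and $W(s,s)=1$.

\begin{lemma}\label{structure}
For $0\leq i\leq k_0$, $k_0>n$, let
$C_i=\sum_{j=0}^i(-1)^{i-j}\binom ij\cH_{k_0+j}\Delta^{i-j}$.
Then $C_i$ has order at most $2k_0+i+1$. The operator $u\mapsto C_i(2ug)$ has order at most $2k_0+i$, and its symbol of this order at the unit covector $\dot\gamma(s)$ is $2^i\,\sD_t^iW(s,t)|_{t=s}$.
\end{lemma}

\begin{proof}
For nearby points $x,y$ let $z=\exp_x^{-1}y$, $d=|z|$ and $G_\tau=(4\pi\tau)^{-n/2}e^{-d^2/4\tau}$. The heat kernels of $D^2$ and $\Delta$ have expansions $G_\tau U(\tau;x,y)$, where $U(0)$ is $\Theta^{-1/2}$ times parallel transport.

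For a smooth amplitude $v(\tau;x,y)$ we have, as formal series in $\tau$,
\begin{equation}\label{ampl}
\int G_\tau\, v\,h(y)\,dy=\sum_{l\geq0}\tau^lB_le^{-\tau\Delta}h ,
\end{equation}
where $B_l$ is a differential operator of order at most $l$. For scalar $h$ its symbol of order $l$ is the Taylor term of degree $l$ of $\Theta^{1/2}v(0)$, evaluated at $z=2\ii\xi$. Indeed, the amplitude of $\tau^{j+l}\nabla^le^{-\tau\Delta}$ begins with $\tau^j$ times a Hermite polynomial $(z/2)^{\otimes l}+O(\tau)$, and these products form a basis of the polynomials in $(z,\tau)$. At $\tau=0$ this amplitude vanishes if $j>0$ and is $\Theta^{-1/2}(z/2)^{\otimes l}$ if $j=0$. If $v$ is instead a differential operator of order $\rho$ in $y$, integration by parts gives (\ref{ampl}) with $B_l$ of order at most $l+\rho$.

Put $s=\alpha t$, $s'=(1-\alpha)t$ and $\tau=ss'/t$, so that $G_sG_{s'}=(4\pi t)^{-n/2}G_\tau$. After identifying the spinor bundles as in \cite{BG}, Duhamel's formula reads
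$$
\delta_h\Tr(fe^{-tD^2})=-t\int_0^1\Tr\big(fe^{-sD^2}(\delta_hD^2)e^{-s'D^2}\big)d\alpha .
$$
We may symmetrize the integrand in $s$ and $s'$. A power series in $s,s'$ then becomes one in $t$ and $ss'=t\tau$. We will see that the result is
$$
(n-1)N(4\pi t)^{-n/2}\int_0^1\!\!\iint f(x)\,G_\tau\sum_{a\geq0}t^av_a\,h(y)\,dy\,dx\,d\alpha
$$
with differential operators $v_a$ as above. By (\ref{defH}), a term $t^a\tau^lBe^{-\tau\Delta}$ contributes $\pi(k)B\Delta^{k-c}$ to $\cH_k$ for $k\geq c$, where $c=a+l$ and
$$
\pi(k)=(-1)^c\frac{b_{k-a}\,k!}{b_k\,(k-c)!}.
$$
Since $b_{k-1}/b_k=2(2k+1)/k$, this is a polynomial of degree $c$ with leading coefficient $(-1)^c4^a$. So terms with $c<i$ do not contribute to $C_i$. If $B$ has order at most $c+\epsilon$, the contribution to $C_i$ has order at most $2k_0+2i-c+\epsilon$. Thus an operator $v_a$ of order at most $a+\epsilon$ contributes order at most $2k_0+i+\epsilon$, and this order is reached only by terms with $c=i$.

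For general $h$ we have $\delta_hD^2=\nabla^*h_0\nabla+h_1\nabla+h_2$, where $h_j$ is linear in the $j$-jet of $h$. At most one derivative falls on each heat kernel. Including the factor $t$, the singular factors that arise are $z\otimes z/\tau$ in front of $h_0$, and $s'z/\tau$ or $sz/\tau$ in front of $h_0$ or $h_1$. Integration by parts turns $z/\tau$ into a derivative. Hence $v_0$ has order at most one and every $v_a$ has order at most two. This proves the first claim.

Now let $h=2ug$. Then $-\delta_hD^2=\frac12uD^2+DuD+\frac12D^2u$, so the variation equals
$$
\Tr(fue^{-tD^2})-\partial_t\!\int_0^t\!\Tr(fe^{-sD^2}ue^{-s'D^2})ds+\int_0^t\!\Tr(fDe^{-sD^2}uDe^{-s'D^2})ds .
$$
The first term adds an operator of order zero to $\cH_k$ and can be ignored. Write $U=U(s;x,y)$ and $U'=U(s';y,x)$. Let $e_x,e_y$ denote Clifford multiplication by the unit tangent of the geodesic from $x$ to $y$. Modulo smooth terms vanishing at $s=s'=0$, the other two terms give, for $(n-1)N\sum t^av_a$,
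\begin{multline*}
(n-1)\tr(UU')-\frac{d^2}{4\tau}\big(\tr(UU')+\tr(e_xUe_yU')\big)\\
+\frac d{2\tau}\big(s'\tr(e_xU\,D_yU')-s\tr(D_xU\,e_yU')\big).
\end{multline*}
The first bracket vanishes if $s=0$ or $s'=0$, because parallel transport intertwines $e_x$ and $e_y$. It is therefore divisible by $ss'=t\tau$.

For the second bracket let $U_0=U(0;y,x)$ and apply $D_y$ to $e_yU_0=U_0e_x$. With the transport equation for $U_0$ this gives
$$
-\frac{n-1}dU_0-e_yD_yU_0=(D_yU_0)e_x+\sum_je_jU_0\,(J^{-1}e_j),
$$
where the $e_j$ form an orthonormal basis of $e_y^\perp$. Multiplying by $U_0^*$ and taking the trace we get
$$
2d\tr(e_xU_0^*D_yU_0)=N\Theta^{-1}\big(\tr\mathbf J^{-1}-(n-1)\big).
$$
The same holds with $x$ and $y$ exchanged. The higher Taylor terms of the second bracket give, after symmetrization, smooth multiples of $t^2z/\tau$ and of $t$. So modulo terms $t^av_a$ with $v_a$ of order less than $a$, the amplitude is
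$$
\Theta^{-1}\Big(1+\frac t{4\tau}\Big(\frac{\tr\mathbf J^{-1}}{n-1}-1\Big)\Big).
$$
The inner bracket vanishes at $z=0$, so no negative power of $\tau$ appears when (\ref{ampl}) is applied. The factor $t/4\tau$ changes neither $c$ nor the leading coefficient of the contribution. Hence the symbol of $C_i$ is $(-1)^ii!\,|\xi|^{2k_0}$ times the Taylor term of degree $i$ of $W$ at $z=2\ii\xi$, as claimed.
\end{proof}

\section{Positivity along geodesics}\label{sec-pos}

Call a metric $g'$ on a closed connected spin $n$-manifold $M'$ a \emph{competitor} of $g$ if it has the same heat coefficients. Call a metric \emph{$r$-bounded} if its injectivity radius is at least $10r$ and its curvature is bounded by $r^{-2}$. A \emph{slice} $\cS=\cS(M',\hat g,r)$ is the set of smooth $r$-bounded metrics $g'$ on $M'$ with
$$
\Div_{\hat g}g'=0,\qquad g'\geq r\hat g,\qquad\|g'\|_{C^1(\hat g)}\leq 1/r .
$$
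Every metric close to $\hat g$ is isometric to one with $\Div_{\hat g}g'=0$. This is the affine form of the slice theorem \cite{Ebin}; it follows by applying the implicit function theorem and elliptic regularity to $X\mapsto\Div_{\hat g}(\exp X)^*g'$. There are countably many closed manifolds, and $\mathcal R(M')$ is second countable. So countably many slices, with $1/r\in\mathbb N$, contain all metrics up to isometry. From now on we fix one slice $\cS$.

A sequence of metrics $g_\mu$, $\mu\to\infty$, on a fixed manifold is of \emph{type $K$} if it is uniformly positive and
$\|g_\mu\|_{H^j}\leq C_j(1+\mu^{j-K})$ for all $j$. For $1\leq\lambda\leq\mu$, a smooth frequency cutoff at $\lambda$ splits such a sequence as
\begin{equation}\label{split}
g_\mu=b+h,\quad\|b\|_{H^j}\leq C_j(1+\lambda^{j-K}),\quad\|h\|_{H^j}\leq C_j\max(\lambda^{j-K},\mu^{j-K}).
\end{equation}

\begin{lemma}\label{baire}
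Let $Z\subset\mathcal R(M)$ be non-meagre. There is $g\in Z$ such that the following holds for all large $K$. Every sequence of type $K$ which converges to $g$ in $H^{K-1}$ can be changed by $O(\mu^{-\infty})$ in $C^\infty$ to a sequence $g_\mu\in Z$. If $g'_\mu\in\cS$ is a competitor of $g_\mu$, then $g_\mu'$ is of type $K$.
\end{lemma}

\begin{proof}
The set $Z$ is dense in some non-empty open set $U$. Any $g\in Z\cap U$ has the first property, since $U$ contains a $C^j$-neighbourhood of $g$ for some $j$.

Fix a background connection $\partial$. After integration by parts, $A_k(g')$ is a sum of integrals
\begin{equation}\label{monomial}
\int F(x,g')\,\partial^{j_1}g'\cdots\partial^{j_l}g',\qquad j_i\leq k,\quad\sum j_i\leq2k .
\end{equation}
For uniformly positive metrics bounded in $C^1$, the Gagliardo--Nirenberg inequalities give
\begin{equation}\label{GN}
A_k(g')=\int\mathfrak q_{g'}(\partial^kg',\partial^kg')+O\big(1+\|g'\|_{H^k}^{2-1/k}\big),
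\end{equation}
where $\mathfrak q_{g'}$ has the symbol (\ref{qk}). This symbol is non-negative and vanishes only on the tensors $\xi\otimes\zeta+\zeta\otimes\xi$, on which the symbol of $\Div_{\hat g}$ is injective. G\aa rding's inequality gives $\|g'\|_{H^k}^2\leq C_k(1+|A_k(g')|)$ on $\cS$ for all $k>n$. Finally $|A_k(g_\mu)|\leq C_k\|g_\mu\|_{H^k}^2$ by (\ref{GN}).
\end{proof}

A \emph{test polynomial} is a real even polynomial $P$ of positive degree with positive leading coefficient. For a geodesic $\gamma$ and $a\in C_c^\infty(\RR)$ set
$$
E_P^\gamma(a)=\int\overline{a(s)}\;P(\sD_t)\big[W(s,t)a(t)\big]_{t=s}\,ds .
$$
This is a Hermitian form with real coefficients, so we may take $a$ real. We say that $E_P\geq0$ for a metric if this holds for all its geodesics and all $a$.

Let $P$ be a test polynomial of degree $m\geq4$. Take $K$ large compared with $m$ and $n$, put $k_0=4K$, and define
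$$
F_\mu=\mu^{2K}\sum_{j=0}^mc_j\,\mu^{-2(k_0+j)}A_{k_0+j},\qquad\text{where }
\sum_jc_jx^j=P\big(\tfrac\mu2(x-1)\big).
$$

\begin{lemma}\label{probe}
\begin{enumerate}
\item If $g_\mu$ is of type $K$ and $E_P\geq0$ for each $g_\mu$, then $\liminf F_\mu(g_\mu)\geq0$.
\item Suppose $E_P^\gamma(a)<0$ for a geodesic of $g$ and a function $a$ supported in an interval of length less than $\inj(g)/2$. Then there is a sequence $g_\mu$ of type $K$, converging to $g$ in $H^{K-1}$, with $\lim F_\mu(g_\mu)<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Reduction to the Hessian.} Use (\ref{split}) with $\lambda=\mu^{1/2}$, and let $k_0\leq k\leq k_0+m$. Since $c_j=O(\mu^m)$, errors $o(\mu^{2k-2K-m})$ in $A_k$ are negligible. The value and the gradient of $A_k$ at $b$ are $O(\lambda^{2k})=O(\mu^k)$, so they are negligible.

The cubic Taylor remainder consists of monomials (\ref{monomial}) in $b+th$, $0\leq t\leq 1$, and three factors $h$. With $j^*=\min(j,K)$ we have
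$$
|\partial^j(b+th)|\leq C\mu^{j-j^*/2},\qquad|\partial^jh|\leq C\mu^{j-j^*/2-K/2+n}.
$$
If $\sum j_i=2k-l$, then $\sum j_i^*\geq2K-l$, because no $j_i$ exceeds $k$. So the remainder is $O(\mu^{2k-5K/2+3n})$, which is negligible. Thus
$$
F_\mu(g_\mu)=\cF(\mu^Kh,\mu^Kh)+o(1),\qquad\cF=\tfrac12\sum_jc_j\mu^{-2(k_0+j)}A_{k_0+j}''(b).
$$

From now on all operators belong to $b$. Set
$$
S=\mu^{-2}\Delta,\quad T=\tfrac\mu2(S-1),\quad\la T\ra=(1+T^2)^{1/2},\quad\|\cdot\|_j=\|(\lambda^2+\Delta)^{j/2}\cdot\|_{L^2}.
$$
The metrics $\lambda^2b$ have uniformly bounded geometry, so elliptic estimates are uniform in these norms. By (\ref{split}), a natural operator $B$ of order at most $l_1+l_2$ and weight at most $l_1+l_2+K/2$ satisfies $|(Bu_1,u_2)|\leq C\|u_1\|_{l_1}\|u_2\|_{l_2}$. Note also that $\|\cdot\|_{j-1}\leq\lambda^{-1}\|\cdot\|_j$.

Let $LX$ be the trace-free part of $\mathcal L_Xb$. Let $X$ solve $L^*LX=\mu^KL^*h$ on the part of the spectrum of the elliptic operator $L^*L$ above $\lambda^2$, and vanish on the rest. Then
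$$
\mu^Kh=2ub+\mathcal L_Xb+\vartheta,\qquad\tr\vartheta=0,\qquad\|\Div\vartheta\|_j\leq C\mu^K\lambda^{j+1},
$$
and $\|u\|_j+\|\vartheta\|_j+\|X\|_{j+1}\leq C\mu^{\max(j,K)}$. Diffeomorphism invariance gives $A_k''(\mathcal L_Xb,h_1)=-A_k'(\mathcal L_Xh_1)$, so the terms containing $X$ are negligible. The last term of (\ref{hess}) is negligible for the same reason. Since $\cH_{k_0+j}=\sum_i\binom jiC_i\Delta^{j-i}$, we get for $h_1=2ub$ and for $h_1=\vartheta$
\begin{equation}\label{expand}
\cF(2ub,h_1)=\mu^{-2k_0}\sum_{i=0}^m\frac{(2\mu)^{-i}}{i!}\big(C_iP^{(i)}(T)h_1,u\big)+o(1).
\end{equation}
From each power $T^j$ we move $\min(j,m/2)$ factors to the other side. A commutator with $T$ gives a factor $\mu^{-1}$ and raises the order by at most one. The $i$-th summand becomes a sum of terms
\begin{equation}\label{terms}
\mu^{-2k_0-l}(B\,T^{j_1}h_1,T^{j_2}u),
\end{equation}
with $l+j_1+j_2\leq m$, $j_1\leq(m/2-i)_+$ and $j_2\leq m/2$. Here $B$ is a multiple of the $(l-i)$-fold commutator of $C_i$ with $\Delta$. Put
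$$
\sN_j=\mu^{-k_0}\|\la T\ra^ju\|_{k_0},\quad\sN=\sN_{m/2},\quad
\sM=\mu^{m/2}\sum_{k=k_0}^{k_0+m}\mu^{-k}\|\vartheta\|_k .
$$
Then $\sN_0\leq C$. For $l+2j\leq m$ the spectral theorem gives
\begin{equation}\label{norms}
\mu^{-k_0-l}\|T^ju\|_{k_0+l}\leq C\sN_{j+l/2},\qquad
\mu^{-k_0-l}\|T^j\vartheta\|_{k_0+l}\leq C\mu^{j-m/2}\sM .
\end{equation}

\emph{The trace-free part.} By (\ref{qk}),
$$
\tfrac12A_k''(\vartheta,\vartheta)=\kappa_k(\Delta^k\vartheta,\vartheta)+O\big(\|\vartheta\|_k(\|\vartheta\|_{k-1}+\|\Div\vartheta\|_{k-1})\big).
$$
The polynomial $\mu^{-m}\sum_jc_j\kappa_{k_0+j}x^j$ converges to a positive multiple of
$$
\frac{(x-1)^m}{n-1}+\int_0^1t^{2k_0-n-1}(t^2x-1)^mdt ,
$$
which is at least $c(1+x)^m$ for $x\geq0$. Hence $\cF(\vartheta,\vartheta)\geq c\sM^2-o(1)$.

\emph{The mixed part.} Let $h_1=\vartheta$ in (\ref{terms}). By Lemma~\ref{structure}, $B$ has order at most $2k_0+l+1$, and at most $2k_0+l$ if $i=0$. By (\ref{norms}) the term is $O(\mu^{-1}\sM\sN)$ if $i\geq2$, and $O(\sM\sN)$ if $i\leq1$.

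For $i\leq1$ we can gain one order, as the bound just used for the order of $C_i$ equals its weight. The curvature-free part of a natural operator from symmetric $2$-tensors to functions is a combination of the operators $\Delta^j\tr$ and $\Delta^{j-1}\Div\Div$. If $l>i$, this part of $B$ vanishes and the order drops. If $l=i$, we expand $T^{j_1}$ in powers of $\Delta$. The curvature-free part of each $B\Delta^j$ is negligible on $\vartheta$, and the rest has lower order. Each lost order gains a factor $\lambda^{-1}$. Altogether $|\cF(2ub,\vartheta)|\leq o(1)(1+\sM)\sN$.

\emph{The conformal part.} Let $h_1=2ub$. Now $B$ has order at most $2k_0+l$. The term with $j_1=j_2=m/2$ equals
$$
(p_m+o(1))\,\mu^{-2k_0}\|S^{k_0/2}\mu^{k_0}T^{m/2}u\|_{L^2}^2+o(1),
$$
where $p_m$ is the leading coefficient of $P$, and it is at least $c\sN^2-C$. All other terms are $O(\sN\,\sN_{(m-1)/2})$ by (\ref{norms}). By interpolation $\cF(2ub,2ub)\geq c\sN^2-C$.

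To prove (1) we may therefore assume that $\sN$ is bounded, and it suffices to show $\liminf\cF(2ub,2ub)\geq0$. We use the semiclassical calculus with parameter $1/\mu$, at the level of principal symbols \cite{Zw}. It is uniform here, since the $j$-th derivatives of all symbols are $O(1+\lambda^{j-K/2})$.

Let $0\leq\chi\leq1$ be a cutoff equal to $1$ near $1$, and let $z=S^{k_0/2}\chi(S)u$. Then $\|T^jz\|_{L^2}\leq C$ for $j\leq m/2$, and the top term is at least $p_m\|T^{m/2}z\|^2_{L^2}-o(1)$. In every other term one factor is measured by $\sN_{(m-1)/2}$. The part of that factor outside any fixed neighbourhood of $S=1$ is $O(\mu^{-1/2})$. Hence
\begin{equation}\label{reduced}
\cF(2ub,2ub)\geq\sum_{j_1,j_2\leq m/2}\big(\mathrm{Op}(w_{j_1j_2})T^{j_1}z,T^{j_2}z\big)-o(1)
\end{equation}
with compactly supported symbols $w_{j_1j_2}$. Let $G^s$ be the geodesic flow. The commutator with $T$ acts on symbols as $\sD$ along $G^s$. So by Lemma~\ref{structure} and the Leibniz rule, the same rearrangement applied to $E_P^\gamma$ gives
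$$
E_P^\gamma(a)=\sum\int w_{j_1j_2}(\dot\gamma(s))\,\sD^{j_1}a\;\overline{\sD^{j_2}a}\,ds .
$$

Fix a real $\psi\in C_c^\infty(-1,1)$ with $\int\psi^2=1$, and let $Y(s)=\ell^{-1/2}\psi(s/\ell)e^{\ii sT}z$. By Egorov's theorem the sum in (\ref{reduced}) equals
$$
\sum\int\big(\mathrm{Op}(w_{j_1j_2}\circ G^s)\sD^{j_1}Y,\sD^{j_2}Y\big)ds+O(1/\ell)+o(1).
$$
Given $\ell$ and $\delta>0$, choose the support of $\chi$ and a partition $\sum\varrho_\alpha^2=1$ near the unit cosphere bundle so fine that, for $|s|\leq\ell$, each $w_{j_1j_2}\circ G^s$ is within $\delta$ of $w_{j_1j_2}(\dot\gamma_\alpha(s))$ on the support of $\varrho_\alpha$, for some geodesic $\gamma_\alpha$. The last sum is then $\sum_\alpha E_P^{\gamma_\alpha}(\mathrm{Op}(\varrho_\alpha)Y)+O(\delta)+o(1)$, where the forms are applied to $L^2$-valued functions of $s$. Each summand is at least $-o(1)$, since $E_P\geq0$ for $g_\mu$ and $b-g_\mu\to0$ in $C^{m+2}$. Letting $\mu\to\infty$, $\delta\to0$ and $\ell\to\infty$ proves (1).

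\emph{Proof of (2).} Take polar coordinates $(s,\omega)$ around a point of $\gamma$ shortly before the support of $a$, with volume element $\upsilon\,ds\,d\omega$. Let $\chi(\omega)$ be supported near the direction of $\gamma$, and set
$$
u=\upsilon^{-1/2}\chi(\omega)a(s)\cos\mu s,\qquad g_\mu=(1+2\mu^{-K}u)g .
$$
The reduction above and (\ref{expand}) apply with $b=g$. On $e^{\ii\mu s}\upsilon^{-1/2}\chi a$ the operator $T$ acts as $a\mapsto\sD a$, up to an amplitude which is $O(1/\mu)$ in $C^\infty$. By Lemma~\ref{structure},
$F_\mu(g_\mu)\to\frac12\int\chi(\omega)^2E_P^{\gamma_\omega}(a)\,d\omega<0$.
\end{proof}

\begin{prop}\label{positivity}
For $g$ outside a meagre set the following holds. If $P$ is a test polynomial of degree at least four and $E_P\geq0$ for a competitor $g'\in\cS$, then $E_P^\gamma(a)\geq0$ for all geodesics $\gamma$ of $g$ and all $a$ supported in an interval of length less than $\inj(g)/2$.
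\end{prop}

\begin{proof}
Suppose the statement fails for $g$ and $P$. By G\aa rding's inequality $E_{P+\delta}(a)\geq c\|a\|^2_{H^{m/2}}$ for $g'$, so the statement also fails for a polynomial with rational coefficients. It is thus enough to treat one $P$. Suppose the set $Z$ of exceptions is non-meagre. Take $g\in Z$ from Lemma~\ref{baire}, and move the sequence of Lemma~\ref{probe}(2) into $Z$. The corresponding competitors are of type $K$ and satisfy $E_P\geq0$. Since $F_\mu(g'_\mu)=F_\mu(g_\mu)$, this contradicts Lemma~\ref{probe}(1).
\end{proof}

\section{Concentrated deformations}\label{sec-bump}

In this section $K$ is large compared with $n$, sequences are indexed by $\nu\to\infty$, and
$$
k=K+1,\qquad p=K-\tfrac{n-1}2,\qquad\beta=\tfrac{n+1}2 .
$$
A sequence \emph{marked by $H$ at $x$} is a sequence
$$
g_\nu=g+\nu^{n/2-K}H(\nu y)+O(\nu^{-\infty}),
$$
where $y$ are normal coordinates at $x$, and $H\in C_c^\infty$ is a symmetric $2$-tensor with $q_k(H)=1$. It is of type $K$ and converges to $g$ in $H^{K-1}$. By (\ref{GN}), $\nu^{-2}A_k(g_\nu)\to1$.

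An even polynomial $Q$ is \emph{admissible} if it is positive for $\tau\neq0$ and divisible by $\tau^{2k}$. Set
$$
Q_\nu(\tau)=\nu^{2p}Q(\tau/\nu),\quad\QI(\tau)=\int_0^1Q(t\tau)dt,\quad\QII(\tau)=\int_0^1(1-t)Q(t\tau)dt .
$$
For a symmetric matrix $R$ of size $n-1$, with trace-free part $R^\circ$, define
$\sigma_Q(\tau)[R]=\sigma^{\rm t}_Q(\tau)|\tr R|^2+\sigma_Q^\circ(\tau)|R^\circ|^2$, where
$$
\sigma^{\rm t}_Q=\frac{4\beta\big((\beta+1)\QII-\beta\QI^2/Q\big)}{(n-1)^2\tau^4},\qquad
\sigma^\circ_Q=\frac{(2n+6)\QII+Q-4\QI}{(n-1)\tau^4}.
$$
For a line $L\subset\RR^n$ let $R_{H,L}(s)$ be the linearization in $H$ of the Jacobi operator along $L$. For a unit vector $e$ put
$$
I_Q(H,e)=\frac1{2\pi}\int\sigma_Q(\tau)\big[\hat R_{H,\RR e}(\tau)\big]d\tau .
$$

A \emph{filter} $\phi$ is a real even function in $C_c^\infty(\RR\setminus0)$, multiplied either by the trace map or by the identity map of symmetric matrices. We write $\sigma_Q\geq\pm|\phi|^2$ if $\sigma_Q(\tau)[R]\geq\pm|\phi(\tau)R|^2$ for all $\tau$ and $R$. Along a geodesic of the $\nu$-th metric of a sequence, a filter defines the potential
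$$
V_\phi(s)=\big|\phi(\sD/\nu)\,\nu^{p-2}R\big|^2(s).
$$
This is a continuous even function of the vector $\dot\gamma(s)$.

\begin{lemma}\label{effective}
Let $Q$ be admissible.
\begin{enumerate}
\item If $\sigma_Q\geq\pm|\phi|^2$, then for any sequence of type $K$
$$
E^\gamma_{Q_\nu}(a)\geq\pm\int a^2V_\phi\,ds-o(1)\|a\|_{H^1}^2,
$$
uniformly in $\gamma$ and $a$.
\item Let $g$ be $r$-bounded and let $g_\nu$ be marked by $H$ at $\gamma(s_0)$, where $|s_0|<r$. Let $\gamma_\nu$ be geodesics of $g_\nu$ with $\dot\gamma_\nu(0)=\dot\gamma(0)+o(1/\nu)$. For a test polynomial $P$ of degree at most $K$, $a\in C_c^\infty(-r,r)$ and $\delta>0$, there are $a_\nu\in C_c^\infty(-r,r)$ converging uniformly to $a$ with
$$
\limsup E^{\gamma_\nu}_{P+Q_\nu}(a_\nu)\leq E_P^\gamma(a)+I_Q(H,\dot\gamma(s_0))\,a(s_0)^2+\delta .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Give $a^{(l)}$ and $R^{(l-2)}$ the weight $l$. Then $E_{\tau^{2j}}(a)$ is an integral of monomials of weight $2j$ which are quadratic in $a$. After integration by parts no factor has weight above $j$. The monomials with only two factors of positive weight make up an $O(n-1)$-invariant quadratic form in $(a^{(j)},aR^{(j-2)})$. We call this the main part.

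We find the main part by expanding to second order at $a=1$, $R=0$. It suffices to take $R$ diagonal, and either scalar or trace-free. Let $\zeta$ be a small diagonal matrix function, and choose $R=\frac12\zeta''+O(\zeta^2)$ so that $(1+\zeta)^{-1/2}$ solves the Jacobi equation. With $\la\zeta\ra$ the mean of $\zeta$ on $[s,t]$,
$$
\mathbf J=(1+\zeta(s))^{-1/2}(1+\zeta(t))^{-1/2}(1+\la\zeta\ra).
$$
In $E_Q$, products of the form $f_1(s)f_2(t)$, $f_1(s)\la f_2\ra$ or $f_1(t)\la f_2\ra$, and $\la f_1\ra\la f_2\ra$ give the Fourier multipliers $Q$, $\QI$ and $2\QII$. Linear terms, and functions of $s$ or of $t$ alone, give zero.

If $\zeta$ is scalar, then $W=\mathbf J^{-\beta}$. With $1+\alpha=a(1+\zeta)^{\beta/2}$ we get
$$
Q|\hat\alpha|^2-2\beta\QI\operatorname{Re}\hat\alpha\bar{\hat\zeta}+\beta(\beta+1)\QII|\hat\zeta|^2 .
$$
If $\zeta$ is trace-free, the relevant second order part of $W$ is
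$$
\Big(\frac14+\frac1{2(n-1)}\Big)\tr\la\zeta\ra^2+\frac1{2(n-1)}\tr\Big(\la\zeta\ra-\frac{\zeta(s)+\zeta(t)}2\Big)^2 .
$$
Insert $\hat\zeta=-2\tau^{-2}\hat R$ and complete the square. If we replace $aR^{(j-2)}$ by $(aR)^{(j-2)}$, the main part of $E_{Q_\nu}(a)$ becomes
\begin{equation}\label{square}
\frac1{2\pi}\int\Big(Q_\nu(\tau)\big|\hat a+c(\tau/\nu)\tau^{-2}\tr\widehat{aR}\big|^2+\sigma_Q(\tau/\nu)\big[\nu^{p-2}\widehat{aR}\big]\Big)d\tau
\end{equation}
with a bounded function $c$.

We now estimate the errors. Let $\tau^{2j}$ occur in $Q$, and set $B=\nu^{j-p}$. On each unit interval $I$ we have $|R|\leq C$, and $\|R^{(j-2)}\|_{L^2(I)}\leq CB$ by the trace theorem at scale $1/\nu$. Put $X_I=\|a\|_{H^1(I)}+B^{-1}\|a^{(j)}\|_{L^2(I)}$. By interpolation, a factor of weight $l\geq1$ has $L^2(I)$-norm $O(B^{(l-1)/(j-1)})$. If $l<j$, it has supremum norm $O(B^{(l-1/2)/(j-1)})$. For derivatives of $a$ these bounds are multiplied by $X_I$. So monomials with three or more factors of positive weight are $o(B^2)X_I^2$, and $(aR)^{(j-2)}-aR^{(j-2)}$ is $o(B)X_I$ in $L^2(I)$. Summing over $I$, we see that $E_{Q_\nu}(a)$ differs from (\ref{square}) by $o(1)X^2$, where
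$$
X^2=\|a\|_{H^1}^2+\int Q_\nu|\hat a|^2d\tau .
$$

The first term of (\ref{square}) is non-negative and at least $cX^2-C\|a\|_{H^1}^2$. It therefore absorbs errors $o(1)X^2$, up to $o(1)\|a\|_{H^1}^2$. The second term is at least $\pm\|\phi(\sD/\nu)\nu^{p-2}aR\|^2_{L^2}$. Write $\phi=(\ii\tau)^{k-2}\tilde\phi$. As above, $\nu^{p-k}(aR)^{(k-2)}$ may be replaced by $a\,\nu^{p-k}R^{(k-2)}$; if $Q$ vanishes to order $2j>2k$, use $j$ in place of $k$. The operator $\tilde\phi(\sD/\nu)$ is convolution with a Schwartz function at scale $1/\nu$, and $H^1\subset C^{1/2}$. So commuting it with $a$ costs $o(1)\|a\|_{H^1}$. This proves (1).

For (2) take $a_\nu=a+a(s_0)\nu^{1/2-p}z(\nu(s-s_0))$ with $z\in C_c^\infty(\RR)$. Then $E_P^{\gamma_\nu}(a_\nu)\to E^\gamma_P(a)$, and $X$ is bounded. After rescaling, the main part converges to
$$
a(s_0)^2\Big(\frac1{2\pi}\int Q\big|\hat z+c\tau^{-2}\tr\hat R_{H,\RR\dot\gamma(s_0)}\big|^2d\tau+I_Q(H,\dot\gamma(s_0))\Big).
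$$
The integral can be made arbitrarily small by the choice of $z$.
\end{proof}

We call a filter \emph{normalized} if $\|\phi(\sD)R_{H,L}\|_{L^2}^2\leq q_k(H)$ for all $H$ and all lines $L$.

\begin{lemma}\label{flat}
\begin{enumerate}
\item Let $\eta,\theta>0$ and let $e$ be a unit vector. There are a normalized filter $\phi$, admissible $Q^\pm$ with $\sigma_{Q^\pm}\geq\pm|\phi|^2$, and $H\in C_c^\infty$ with $q_k(H)=1$ and $I_{Q^\pm}(H,e)<\pm1+\eta$. Moreover, for all $H'$ and all lines $L_1,L_2$ at angle at least $\theta$,
\begin{equation}\label{twolines}
\|\phi(\sD)R_{H',L_1}\|^2_{L^2}+\|\phi(\sD)R_{H',L_2}\|^2_{L^2}\leq(1+\eta)q_k(H').
\end{equation}
\item Let $e_1,e_2$ be unit vectors. There are normalized filters $\phi_i$, admissible $Q^i$ with $\sigma_{Q^i}\geq-|\phi_i|^2$, and $H\in C_c^\infty$ with $q_k(H)=1$ and $I_{Q^1}(H,e_1)+I_{Q^2}(H,e_2)<-1$.
\end{enumerate}
\end{lemma}

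\begin{proof}
In the notation of (\ref{qk}), the linearization of $\Ric(e,e)$ has the symbol
$(|\xi|^2+(n-2)(\xi\cdot e)^2)f+\frac12|\xi|^2\theta(e,e)$.
Let $\rho_e(\xi)$ be the tensor with $\zeta=0$ which represents this functional for the inner product $|\xi|^{2k}(|f|^2+\kappa_k|\theta|^2)$. Let $\Gamma_\xi(e,w)$ be the inner product of $\rho_e$ and $\rho_w$. For unit vectors $e,w$ the $f$-components contribute at least $|\xi|^{4-2k}$. The $\theta$-components contribute at least $-|\xi|^{4-2k}/(4\kappa_k(n-1))$. Hence $\Gamma_\xi(e,w)>0$.

Define $\omega>0$ by $\omega(\tau)^{-2}=(2\pi)^{1-n}\int_{\xi\cdot e=\tau}\Gamma_\xi(e,e)$. The Cauchy--Schwarz inequality on each hyperplane $\xi\cdot e=\tau$ gives
\begin{equation}\label{sharp}
\|\omega(\sD)\tr R_{H,\RR e}\|_{L^2}^2\leq q_k(H),
\end{equation}
with equality if $\hat H(\xi)$ is $\rho_e(\xi)$ times a function of $\xi\cdot e$. The linearized curvature does not depend on $\zeta$, so the same argument shows that a small multiple of any filter is normalized.

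(1) Let $0\leq\chi\leq1$ be an even cutoff, equal to $1$ within $\eps$ of $\pm1$ and supported within $2\eps$ of $\pm1$. The filter $\phi=\chi\omega\tr$ is normalized by (\ref{sharp}). Let $T_iH'=\phi(\sD)R_{H',L_i}$, and take adjoints with respect to $q_k$. In Fourier variables the kernel of $T_1T_2^*$ is an integral over the intersection of two hyperplanes, and it is bounded by $C\chi(\tau_1)\chi(\tau_2)/\sin\theta$. So $\|T_1T_2^*\|\leq C\eps/\sin\theta$, and (\ref{twolines}) holds for small $\eps$.

For $Q=\tau^{2j}$ with $j\geq k$, both $\sigma_Q^{\rm t}$ and $\sigma_Q^\circ$ are positive multiples of $\tau^{2j-4}$. Let $Q^+$ be the least multiple of $\tau^{2k}$ with $\sigma_{Q^+}^{\rm t}\geq\omega^2$ on the support of $\chi$. There $\sigma^{\rm t}_{Q^+}/\omega^2=1+O(\eps)$.

Next take $Q=\tau^{2j}\varrho(\tau)$ with $\varrho=\frac14+j^2(\tau^2-1)^2$ and $j$ large. For $0\leq t\leq1$ we have $\varrho(t\tau)\leq C(1+j^2(1-t)^2)\varrho(\tau)$. Hence $\QI\leq CQ/j$ and $\sigma_Q^\circ\geq0$. Substitute $t=e^{-x/2j}$ and use dominated convergence. Uniformly for $||\tau|-1|\geq\eps$ we get $2j\QI/Q\to1$ and $4j^2\QII/Q\to1$, so $\sigma_Q^{\rm t}\geq0$ there. At $\tau=1$ we get $2j\QI\to\frac94$ and $4j^2\QII\to\frac{25}4$. Since $25(\beta+1)<81\beta$, this gives $\sigma_Q^{\rm t}(1)<0$. Let $Q^-$ be the multiple of $Q$ for which $\sigma^{\rm t}_{Q^-}/\omega^2$ has minimum $-1$. The minimum is attained at some $\tau_0$ within $\eps$ of $1$, and $\sigma_{Q^-}\geq-|\phi|^2$.

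Take a non-zero bump function $\psi\geq0$ and define
$$
\hat H_\delta(\xi)=\delta^{-1/2}\psi\big((|\xi\cdot e|-\tau_0)/\delta\big)\rho_e(\xi).
$$
Then $q_k(H_\delta)$ has a positive limit as $\delta\to0$. By rotational symmetry $R_{H_\delta,\RR e}$ is scalar. Equality in (\ref{sharp}) gives
\begin{equation}\label{deficit}
\frac{I_{Q^-}(H_\delta,e)}{q_k(H_\delta)}=-1+O(\delta^2),\qquad\frac{I_{Q^+}(H_\delta,e)}{q_k(H_\delta)}=1+O(\eps).
\end{equation}
Since $\rho_e$ is homogeneous of degree $2-2k$, the tensor $H_\delta$ and all its derivatives in the direction $e$ lie in $H^{k+n+2}(\RR^n)$. Cutting off, mollifying and normalizing gives the required $H$.

(2) If $e_2=\pm e_1$, this follows from (1). Otherwise take $e=e_1$, $Q^1=Q^-$, $\phi_1=\phi$ and $H_\delta$ as above. The inverse Fourier transform of $\rho_e$ on the hyperplane $\xi\cdot e=\tau$ depends continuously on $\tau\neq0$ in $H^{k+n+2}(e^\perp)$. The line $\RR e_2$ projects injectively to $e^\perp$. So $\delta^{-1/2}R_{H_\delta,\RR e_2}$ converges in $H^k(\RR)$ to some $R_0$. The number $\tr R_0(0)$ is a positive multiple of $\int_{\xi\cdot e=\tau_0}\Gamma_\xi(e_1,e_2)$, hence not zero.

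Choose a Lebesgue point $\tau_1>0$ of $|\tr\hat R_0|^2$ with non-zero value, and let $Q^2=\tau^{2k}(c+(\tau^2-\tau_1^2)^2)$. As $c\downarrow0$, the term $-\QI^2/Q$ makes $\int\sigma_{Q^2}[\hat R_0]\,d\tau$ tend to $-\infty$, while the other terms stay bounded. Fix $c$ so that this integral is negative. For small and for large $|\tau|$ we have $\sigma_{Q^2}\geq0$, as for a monomial. So after multiplying $Q^2$ by a small constant we have $\sigma_{Q^2}\geq-|\phi_2|^2$ for a normalized filter $\phi_2$. Now $I_{Q^2}(H_\delta,e_2)\leq-c'\delta$ with $c'>0$, which outweighs the term $O(\delta^2)$ in (\ref{deficit}). We fix a small $\delta$ and approximate as before.
\end{proof}

\begin{lemma}\label{budget}
Let $g_\nu'\in\cS$ be of type $K$, with $\nu^{-2}A_k(g_\nu')\to1$. Let $\phi_1,\phi_2$ be normalized filters. Let geodesics $\gamma_i$ of $g'_\nu$ and measurable sets $J_i\subset[-r,r]$ be given for each $\nu$, and put
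$$
\Lambda=\limsup\Big(\int_{J_1}V_{\phi_1}(\dot\gamma_1)\,ds+\int_{J_2}V_{\phi_2}(\dot\gamma_2)\,ds\Big).
$$
\begin{enumerate}
\item If $J_2$ is empty, or if $\gamma_1(J_1)$ and $\gamma_2(J_2)$ stay a fixed distance apart, then $\Lambda\leq1$.
\item If $\phi_1=\phi_2$ satisfies (\ref{twolines}), and $\dot\gamma_1(J_1)$ stays at distance at least $C\theta$ from $\pm\dot\gamma_2(J_2)$, then $\Lambda\leq1+\eta$. Here $C$ depends only on $\cS$, and distances in $TM'$ are measured with $\hat g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use (\ref{split}) with $\lambda=\nu^{2/3}$. Take a partition $\sum\chi_\alpha^2=1$, subordinate to balls of radius $1/\lambda$ with bounded overlap, such that $|\partial^j\chi_\alpha|\leq C_j\lambda^j$. On each ball change a chart from a fixed atlas affinely, so that $g'_\nu$ is Euclidean at the centre $y=0$. Put $H_\alpha(y)=\nu^{K-n/2}(\chi_\alpha h)(y/\nu)$. For $j\geq k$, (\ref{split}) gives
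$$
\sum_\alpha\|\chi_\alpha\partial^jg'_\nu-\partial^j(\chi_\alpha h)\|_{L^2}^2=o(\nu^{2(j-K)}),\qquad\sum_\alpha\|\partial^jH_\alpha\|^2_{L^2}\leq C_j .
$$
Freezing the coefficients in (\ref{GN}) we obtain $\sum_\alpha q_k(H_\alpha)\to1$.

Inside one ball, the minimizing segment $\gamma_i([-2r,2r])$ is within $O(\lambda^{-2})=o(1/\nu)$ of a straight line. Let $L_{i\alpha}$ be the rescaled line. By the two estimates above and the trace theorem, $\chi_\alpha\nu^{p-k}R^{(k-2)}$ agrees on this segment with a translate of $\nu^{1/2}R^{(k-2)}_{H_\alpha,L_{i\alpha}}(\nu s)$, up to errors whose squared $L^2$-norms have sum $o(1)$. Write $\phi_i=(\ii\tau)^{k-2}\tilde\phi_i$. The kernel of $\tilde\phi_i(\sD/\nu)$ decays rapidly, so times outside $[-2r,2r]$ contribute $o(1)$. Its commutator with the vector $(\chi_\alpha)$ is $O(\lambda/\nu)$. Therefore
$$
\int_{J_i}V_{\phi_i}\,ds\leq\sum_\alpha\|\phi_i(\sD)R_{H_\alpha,L_{i\alpha}}\|^2_{L^2}+o(1),
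$$
where the sum is over the balls meeting $\gamma_i(J_i)$. In case (1) no ball occurs for both values of $i$. In case (2), (\ref{twolines}) applies to the balls that do.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec-proof}

We keep the slice $\cS$ with its constant $r$, and consider only $r$-bounded metrics on $M$. If $0<d_g(x,y)<r/2$, let $v_{xy}(g)$ be the initial vector of the minimizing geodesic from $x$ to $y$. For a marked sequence we have $v_{xy}(g_\nu)=v_{xy}(g)+o(1/\nu)$. The geodesic with initial vector $v$ is $\gamma_v$, and $\pi v$ is the base point of $v$.

A test polynomial is \emph{positive} for $g'\in\cS$ if $E_P^\gamma(a)\geq c\|a\|_{L^2}^2$ for all $\gamma$ and $a$, with some $c>0$. For such $P$ and a $g'$-unit vector $v'$ let
$$
e_{P,\theta}(v')=\inf\frac{E_P^\gamma(a)}{\sum_ja(s_j)^2},\qquad e_P(v')=\sup_{\theta>0}e_{P,\theta}(v').
$$
The infimum is over all $a$, all geodesics $\gamma$ of $g'$, and all sets of times $s_j$, at least $3r$ apart, at which $\dot\gamma$ is within $\theta$ of $\pm v'$. Let $v$ be a unit vector of $(M,g)$. We say that $v'$ \emph{shadows} $v$ if
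$$
e_P(v')\leq E_P^{\gamma_v}(a)
$$
for all $P$ which are positive for $g'$ and all $a\in C_c^\infty(-r,r)$ with $a(0)=1$.

We will often use $P_\ell=\tau^2+\ell^{-2}$ with small $\ell$. For $r$-bounded metrics $E_{P_\ell}(a)=\int(a'^2+(\ell^{-2}+O(1))a^2)ds$. Smoothing and cutting off $e^{-|s|/\ell}$ gives $a_\ell\in C_c^\infty(-r,r)$ with
\begin{equation}\label{aell}
a_\ell(0)=1,\qquad|a_\ell(s)-e^{-|s|/\ell}|\leq\ell,\qquad E_{P_\ell}(a_\ell)<2/\ell+C\ell ,
\end{equation}
where $C$ depends only on $n$ and $r$.

\begin{prop}\label{shadows}
Fix $x\neq y$ in $M$. For $g$ outside a meagre set, if $d_g(x,y)<r/2$, then every competitor $g'\in\cS$ has a vector which shadows $v_{xy}(g)$.
\end{prop}

\begin{proof}
Suppose that no vector of $g'$ shadows $v=v_{xy}(g)$. A positive $P$ of degree $m$ satisfies $E_P(a)\geq c\|a\|^2_{H^{m/2}}$, so it can be replaced by a nearby polynomial with rational coefficients. The unit tangent bundle of $g'$ is compact. Hence there are finitely many rational test polynomials $P_i$, and positive rational numbers $\Lambda_i,\theta,\delta$, with $\theta$ as small as we like, such that
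\begin{enumerate}
\item[(a)] $E_{P_i}(a)\geq\delta\|a\|_{H^1}^2$ for $g'$,
\item[(b)] $E^{\gamma_v}_{P_i}(a)<\Lambda_i$ for some $a\in C_c^\infty(-r,r)$ with $a(0)=1$,
\item[(c)] for each $v'$ there is an $i$ with $e_{P_i,\theta}(v')\geq(1+\delta)\Lambda_i$.
\end{enumerate}
There are countably many choices of these data. Fix one. Let $Z$ be the set of metrics which satisfy the conclusion of Proposition~\ref{positivity} and have a competitor in $\cS$ with (a)--(c). Suppose $Z$ is non-meagre.

Take $g\in Z$ and a large $K$ as in Lemma~\ref{baire}, and let $\eta$ be small. Take $\phi,Q^-,H$ from Lemma~\ref{flat}(1), for $e=v_{xy}(g)$ and an angle much smaller than $\theta$. We get a sequence $g_\nu\in Z$ marked by $H$ at $x$, and competitors $g_\nu'$ satisfying (a), (c) and the hypotheses of Lemma~\ref{budget}. Write $V=V_\phi$.

Let $(P,\Lambda)$ be any pair as in (b). By Lemma~\ref{effective}(2), the form of $P+\Lambda(1-\eta)^{-1}Q^-_\nu$ takes a negative value for $g_\nu$, on a function supported in $(-r,r)$, once $\nu$ is large. By Proposition~\ref{positivity} it takes a negative value for $g_\nu'$. So by Lemma~\ref{effective}(1), $g'_\nu$ has a geodesic and a function $a$ with
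\begin{equation}\label{bound}
E_P(a)<\frac\Lambda{1-\eta}\int a^2V\,ds+o(1)\|a\|_{H^1}^2 .
\end{equation}

We first apply this to $P=P_\ell$ and $\Lambda=2/\ell+C\ell$, where $\ell\ll\theta'\ll\theta$. Integrate the inequality
$$
a(s)^2\leq\frac\ell2\coth(\theta'/\ell)\int_{s-\theta'}^{s+\theta'}(a'^2+\ell^{-2}a^2)
$$
against $V$ and compare with (\ref{bound}). It follows that $g'_\nu$ has a geodesic segment of length $2\theta'$ on which $\int V\geq1-2\eta$. Let $v'_\nu$ be its tangent vector at the midpoint.

Now take any geodesic of $g_\nu'$, with $\nu$ large. By Lemma~\ref{budget}, on each interval of length $r$ the integral of $V$ is at most $1+\eta$, and the times at which $\dot\gamma$ is not within $\theta$ of $\pm v_\nu'$ contribute at most $4\eta$. The remaining times form clusters of diameter less than $r$. These clusters are more than $3r$ apart, because segments of length $10r$ are minimizing. Choosing in each cluster a time $s_j$ where $a^2$ is nearly maximal, we get
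$$
\int a^2V\,ds\leq(1+2\eta)\sum_ja(s_j)^2+C\eta\|a\|_{H^1}^2 ,
$$
with $C$ depending only on $r$. Let $i$ be given by (c) for $v_\nu'$. By (a) the right side is at most
$$
\Big(\frac{1+2\eta}{(1+\delta)\Lambda_i}+\frac{C\eta}\delta\Big)E_{P_i}(a).
$$
For small $\eta$ this contradicts (\ref{bound}) for $(P_i,\Lambda_i)$.
\end{proof}

The next lemma says that a shadow sees a mark at the correct distance. It is essential that its constants do not depend on $K$.

\begin{lemma}\label{reading}
There are $C,\ell_0>0$, depending only on $n$ and $r$, with the following property. Let $v=v_{xy}(g)$ and let $g_\nu$ be marked by $H$ at $\gamma_v(s_0)$, where $0\leq s_0<r/2$. Let $g'_\nu\in\cS$ be competitors, and let $v_\nu'$ shadow $v_{xy}(g_\nu)$. Suppose that $\phi$ is normalized, $\sigma_Q\geq\pm|\phi|^2$, and $I_Q(H,\dot\gamma_v(s_0))\leq I$ with $|I|\leq2$. Then every weak limit $\mathsf V$ of the measures $V_\phi(\dot\gamma_{v_\nu'}(s))ds$ on $[-r,r]$ satisfies
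$$
\pm\int e^{-2|s|/\ell}d\mathsf V\leq I\,e^{-2s_0/\ell}+C\ell\qquad\text{for }\ell\leq\ell_0 .
$$
In particular, for the lower sign and $s_0=0$, we have $\mathsf V(\{0\})\geq-I$.
\end{lemma}

\begin{proof}
Let $P=P_\ell+Q_\nu$. By Lemma~\ref{effective}(1) we have $E_P(a)\geq\int\mathcal E(a)\,ds$ for $g'_\nu$, where
$$
\mathcal E(a)=(1-o(1))a'^2+(\ell^{-2}-C\pm V_\phi)a^2 .
$$
By Lemma~\ref{budget}, $\int V_\phi\leq2$ on intervals of length $2r$. So for small $\ell$ we have $\int\mathcal E(a)\geq\frac12\int(a'^2+\ell^{-2}a^2)$ on every interval of length at least $r$. In particular $P$ is positive for $g_\nu'$. The shadowing property, Lemma~\ref{effective}(2) and (\ref{aell}) give
$$
\limsup e_P(v_\nu')\leq2/\ell+I\,e^{-2s_0/\ell}+C\ell .
$$

In the definition of $e_{P,\theta}$, the gaps between the intervals $[s_j-r,s_j+r]$ have length at least $r$. They contribute non-negatively to $\int\mathcal E(a)$. Letting $\theta\to0$ with $\nu$ fixed, we find
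$$
e_P(v'_\nu)\geq\inf\Big\{\int_{-r}^r\mathcal E(a)\,ds:\ a(0)=1\Big\},
$$
where the potential is now taken along $\gamma_{v_\nu'}$. Write $a=a_0+z$ with $a_0=\cosh((r-|s|)/\ell)/\cosh(r/\ell)$, and let $\|z\|_\ell^2=\int(z'^2+\ell^{-2}z^2)$. Since $z(0)=0$, we have $\|a\|_\ell^2=\|a_0\|_\ell^2+\|z\|_\ell^2$ and $z^2\leq\ell\|z\|_\ell^2$. The terms of $\int(-C\pm V_\phi)a^2$ which contain $z$ are $O(\ell^{1/2}\|z\|_\ell+\ell\|z\|_\ell^2)$. Hence the infimum is at least
$2/\ell\pm\int e^{-2|s|/\ell}V_\phi\,ds-C\ell-o(1)$. Comparing the two bounds gives the inequality. The last statement follows by letting $\ell\to0$.
\end{proof}

\begin{prop}\label{distance}
There are $C,d_0>0$, depending only on $n$ and $r$, with the following property. Fix points $x,y,y_1,y_2$ in $M$. For $g$ outside a meagre set and every competitor $g'\in\cS$:
\begin{enumerate}
\item If $v_1'$ and $v_2'$ shadow $v_{xy_1}(g)$ and $v_{xy_2}(g)$, then $\pi v_1'=\pi v_2'$.
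\item If $d=d_g(x,y)<d_0$, and $v'$ and $w'$ shadow $v_{xy}(g)$ and $v_{yx}(g)$, then $|d_{g'}(\pi v',\pi w')-d|\leq Cd^2$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) For rational $\delta>0$ let $Z$ be the set of metrics having a competitor in $\cS$ with two such shadows whose base points are at least $\delta$ apart. Suppose $Z$ is non-meagre, and take $g$ and $K$ from Lemma~\ref{baire}. Mark $g$ at $x$ by the tensor $H$ of Lemma~\ref{flat}(2) for $e_i=v_{xy_i}(g)$. Pass to a subsequence, and let $\mathsf V_i$ be the limit measure for $\phi_i$ along the $i$-th shadow. Lemma~\ref{reading} gives $\mathsf V_1(\{0\})+\mathsf V_2(\{0\})>1$. This contradicts Lemma~\ref{budget}(1), applied to two short intervals around $0$.

(2) Let $Z$ be the set of exceptions, for a constant $C$ to be chosen. Suppose $Z$ is non-meagre, and take $g$ and $K$ from Lemma~\ref{baire}. Mark $g$ at $y$ by the tensor of Lemma~\ref{flat}(1), for $e=v_{yx}(g)$ and $\eta=d$. Along a subsequence the competitors converge in $C^3$ to a metric $g'_\infty$, and the offending shadows converge to vectors $v',w'$. Let $\mathsf V$ and $\mathsf W$ be the corresponding limit measures for $\phi$.

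Lemma~\ref{reading} gives $\mathsf W(\{0\})\geq1-d$. By Lemma~\ref{budget}(1), the set of $s$ with $\gamma_{v'}(s)\neq\pi w'$ has $\mathsf V$-measure at most $d$. Its complement in $[-r,r]$ is empty or a single point $s_1$; let $c$ be its measure. We apply Lemma~\ref{reading} to both $Q^-$ and $Q^+$, with $s_0=d$, and with $\ell=d$ and $\ell=2d$. This gives
$$
c\,e^{-2|s_1|/d}=e^{-2}+O(d),\qquad c\,e^{-|s_1|/d}=e^{-1}+O(d),
$$
with constants depending only on $n$ and $r$. For small $d_0$ it follows that $s_1$ exists, and that
$$
d_{g'_\infty}(\pi v',\pi w')=|s_1|=d+O(d^2).
$$
If $C$ exceeds the constant in this estimate, we have a contradiction for large $\nu$.
\end{proof}

\begin{lemma}\label{spin}
For $g$ in a residual subset of $\mathcal R(M)$, the spectra of $D^2$ for two different spin structures differ in infinitely many eigenvalues. If $n\equiv3\mod4$, so do the spectra of $D$ and $-D$.
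\end{lemma}

\begin{proof}
Consider the following conditions. All closed geodesics are non-degenerate. They have different lengths unless they agree up to parametrization. The holonomy of a prime closed geodesic on its normal space has no eigenvalue $-1$, and for odd $n$ no eigenvalue $1$.

For geodesics of length at most a given bound, the first condition is open and dense and leaves finitely many geodesics \cite{Ano}. The other conditions are then open. They are dense by local changes near an arc of each geodesic. A conformal factor which is critical in the normal directions changes the length. Adding $\la B(s)y,dy\ra ds$ in Fermi coordinates, with $B$ skew, changes the holonomy by any small rotation. So the conditions hold on a residual set.

Let $\gamma$ be a prime closed geodesic of length $L$, with spinor holonomy $U$ and normal rotation angles $\alpha_l$. The wave trace formula \cite{DG,San} says that for $j=0,1$ the leading singularity of $\Tr(\operatorname{sign}(D)^je^{-\ii t|D|})$ at $t=L$ is
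$$
c_{\gamma,j}\,(t-L-\ii0)^{-1}\sum_\pm\tr\big((\pm\ii\dot\gamma\cdot)^jU^{\pm1}\big),
$$
where $c_{\gamma,j}\neq0$ does not depend on the spin structure.

For $j=0$ the sum is a non-zero multiple of $\prod\cos(\alpha_l/2)$, so it is not zero. Two spin structures differ by a non-zero class in $H^1(M;\mathbb Z_2)$. This class is non-zero on some prime closed geodesic, and there $U$ changes sign. Thus the two wave traces have different singularities.

For $j=1$ and odd $n$, $\tr(\ii\dot\gamma\cdot U)=\pm\prod2\ii\sin(\alpha_l/2)\neq0$. Replacing $U$ by $U^{-1}$ multiplies this by $(-1)^{(n-1)/2}$. For $n\equiv3\mod4$ the two terms are therefore equal, and the trace is singular at $L$. It changes sign with $D$. Finitely many eigenvalues change these traces only by smooth functions, so both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $X\subset M$ be countable and dense. Remove from the residual set of Lemma~\ref{spin} the meagre sets of Propositions~\ref{shadows} and~\ref{distance}, for all points in $X$ and all slices in our countable family. Call the result $\mathcal G$.

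Let $g\in\mathcal G$ and let $g'$ be a competitor. We may assume that $g'$ lies in one of the slices, with $r$ so small that $g$ is $r$-bounded. For $x\in X$, each vector $v_{xy}(g)$ with $y\in X$ has a shadow, and all these shadows have the same base point $\Phi(x)\in M'$. By Proposition~\ref{distance}(2),
$$
\big|d_{g'}(\Phi(x),\Phi(y))-d_g(x,y)\big|\leq C\,d_g(x,y)^2\qquad\text{if }d_g(x,y)<d_0 .
$$
So $\Phi$ extends to a continuous map $M\to M'$ satisfying the same estimate. This map is locally injective. By invariance of domain it is a local homeomorphism, and hence a covering. It preserves the lengths of curves, so it is a local isometry of metric spaces. It is smooth by the Myers--Steenrod theorem. Since $a_0(g)=a_0(g')$, the volumes agree and the covering has one sheet. This proves (1).

Equal Dirac spectra give equal dimensions and equal heat coefficients, and hence an isometry $\Phi$. Pull back the spin structure and the orientation of $M'$ by $\Phi$. Reversing the orientation does not change the spectrum of $D^2$, and for odd $n$ it replaces $D$ by $-D$. So (2) follows from Lemma~\ref{spin}.
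\end{proof}

\begin{proof}[Proof of Remark \ref{remark}]
For each integer $B$, repeat the proof with competitors defined by $|a_k(g')-a_k(g)|\leq B\delta_k$ for all $k$. Before the volume comparison, the heat coefficients of a competitor enter in three places: Lemma~\ref{baire}, the equality $F_\mu(g_\mu')=F_\mu(g_\mu)$, and the hypothesis $\nu^{-2}A_k(g_\nu')\to1$. A bounded error in each $A_k$ is harmless in all three, as the coefficients of $F_\mu$ tend to zero. This proves the first statement. Changing finitely many eigenvalues preserves $n$ and $a_0$, and changes the $a_k$ by a bounded sequence. So the second statement follows from the first and Lemma~\ref{spin}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} B.~Ammann and C.~B\"ar, \emph{The Dirac operator on nilmanifolds and collapsing circle bundles}, Ann. Global Anal. Geom. \textbf{16} (1998), 221--253.

\bibitem{Ano} D.~V. Anosov, \emph{On generic properties of closed geodesics}, Math. USSR Izv. \textbf{21} (1983), 1--29.

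\bibitem{Baer} C.~B\"ar, \emph{The Dirac operator on space forms of positive curvature}, J. Math. Soc. Japan \textbf{48} (1996), 69--83.

\bibitem{BGK} M.~van den Berg, P.~Gilkey and K.~Kirsten, \emph{Growth of heat trace and heat content asymptotic coefficients}, arXiv:1105.1762.

\bibitem{BG} J.-P. Bourguignon and P.~Gauduchon, \emph{Spineurs, op\'erateurs de Dirac et variations de m\'etriques}, Comm. Math. Phys. \textbf{144} (1992), 581--599.

\bibitem{BGO1} T.~P. Branson, P.~B. Gilkey and B.~\O rsted, \emph{Leading terms in the heat invariants}, Proc. Amer. Math. Soc. \textbf{109} (1990), 437--450.

\bibitem{BGO2} T.~P. Branson, P.~B. Gilkey and B.~\O rsted, \emph{Leading terms in the heat invariants for the Laplacians of the de Rham, signature, and spin complexes}, Math. Scand. \textbf{66} (1990), 307--319.

\bibitem{BO} T.~P. Branson and B.~\O rsted, \emph{Conformal indices of Riemannian manifolds}, Compositio Math. \textbf{60} (1986), 261--293.

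\bibitem{CC} A.~H. Chamseddine and A.~Connes, \emph{The spectral action principle}, Comm. Math. Phys. \textbf{186} (1997), 731--750.

\bibitem{Dahl} M.~Dahl, \emph{Dirac eigenvalues for generic metrics on three-manifolds}, Ann. Global Anal. Geom. \textbf{24} (2003), 95--100.

\bibitem{DG} J.~J. Duistermaat and V.~W. Guillemin, \emph{The spectrum of positive elliptic operators and periodic bicharacteristics}, Invent. Math. \textbf{29} (1975), 39--79.

\bibitem{Ebin} D.~G. Ebin, \emph{The manifold of Riemannian metrics}, Proc. Sympos. Pure Math. \textbf{15} (1970), 11--40.

\bibitem{FHL} O.~F\"urst, E.-M. Hekkelman and M.~Leimbach, \emph{Generic properties of the Laplace spectrum and eigenfunctions}, arXiv:2610.40859.

\bibitem{Landi} G.~Landi, \emph{Eigenvalues as dynamical variables}, arXiv:gr-qc/9906044.

\bibitem{LR} G.~Landi and C.~Rovelli, \emph{General relativity in terms of Dirac eigenvalues}, Phys. Rev. Lett. \textbf{78} (1997), 3051--3054.

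\bibitem{MP} R.~J. Miatello and R.~A. Podest\'a, \emph{The spectrum of twisted Dirac operators on compact flat manifolds}, Trans. Amer. Math. Soc. \textbf{358} (2006), 4569--4603.

\bibitem{OPS} B.~Osgood, R.~Phillips and P.~Sarnak, \emph{Compact isospectral sets of surfaces}, J. Funct. Anal. \textbf{80} (1988), 212--234.

\bibitem{San} M.~R. Sandoval, \emph{Wave-trace asymptotics for operators of Dirac type}, Comm. Partial Differential Equations \textbf{24} (1999), 1903--1944.

\bibitem{Uhl} K.~Uhlenbeck, \emph{Generic properties of eigenfunctions}, Amer. J. Math. \textbf{98} (1976), 1059--1078.

\bibitem{W1} S.~Wolpert, \emph{The eigenvalue spectrum as moduli for flat tori}, Trans. Amer. Math. Soc. \textbf{244} (1978), 313--321.

\bibitem{W2} S.~Wolpert, \emph{The length spectra as moduli for compact Riemann surfaces}, Ann. of Math. \textbf{109} (1979), 323--351.

\bibitem{Zel} S.~Zelditch, \emph{Survey of the inverse spectral problem}, arXiv:math/0402356.

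\bibitem{Zw} M.~Zworski, \emph{Semiclassical analysis}, Graduate Studies in Mathematics 138, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
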